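\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amssymb}
\usepackage[letterpaper,hmargin=1.15in,vmargin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\II}{\mathrm{II}}
\newcommand{\db}{\bar\partial}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\numberwithin{equation}{section}
\title[Stable minimal surfaces in codimension two]{Gauss map estimates and compactness for stable minimal surfaces of density below three in $\R^4$}
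\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove an interior estimate for oriented stable minimal surfaces in $\R^4$ with area ratio below three. On each connected piece in a ball of definite size, one of the two Gauss maps has bounded energy. No genus bound is assumed, and the other Gauss map can have arbitrarily large energy. It follows that a varifold limit of oriented stable minimal surfaces is a branched minimal surface near every point of density below three. Unless the limit is a doubled disk, the total curvature stays bounded near such a point along a subsequence. The results also hold in closed oriented four-manifolds with nonnegative isotropic curvature. The proof uses stability to construct two nonzero meromorphic spinors over a double plane, and then shows that their product vanishes. Densities three and higher are not treated.
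\end{abstract}
\maketitle

\section{Introduction}
Stable minimal hypersurfaces have a local theory, which rests on the curvature estimate of Schoen~\cite{Schoen} and the compactness theorem of Schoen and Simon~\cite{SS}. For oriented surfaces in $\R^4$ the global theory is now known: a complete connected stable surface is holomorphic, by Micallef~\cite{Micallef} in the parabolic case and by Li, Wu and Zhou~\cite{LWZ} in general. The corresponding local problem is to find an interior estimate, and to determine the limits of stable surfaces of bounded area and uncontrolled genus. To our knowledge this was open even near a plane of multiplicity two. Theorems~\ref{thm:main} and~\ref{thm:compact} below solve it at all densities less than three.

Throughout, $(M,g)$ is $\R^4$ or a closed oriented four-manifold with nonnegative isotropic curvature. The latter condition means that the complex sectional curvature is nonnegative on totally isotropic planes. Let $F:\Sigma\to M$ be a minimal immersion of an oriented surface without boundary. It is \emph{stable} if the second variation of area is nonnegative on compactly supported normal fields. Areas are counted with multiplicity. We write $U(x,r)$ for the component of $F^{-1}(B_r(F(x)))$ containing $x$, and use this notation only when $F:U(x,r)\to B_r(F(x))$ is proper.

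Rotation by $\pi/2$ in the tangent plane extends to two orthogonal complex structures $J_\pm$ on $F^*TM$, one for each orientation. These are the two Gauss maps. Let $e_\pm$ be the constant multiple of $|\nabla J_\pm|^2$ for which
\begin{equation}\label{eq:split}
 |\II|^2=4(e_++e_-).
\end{equation}
A connected surface in $\R^4$ is holomorphic exactly when $e_+$ or $e_-$ vanishes identically. Holomorphic curves are stable, and their area gives no local control of the sum in \eqref{eq:split}. An interior estimate can therefore bound only one of the two terms.

\begin{theorem}\label{thm:main}
For every $\delta>0$ there are $r_0,\epsilon,C>0$, depending only on $(M,g,\delta)$, with the following property. If $r\le r_0$, $U(x,r)$ is stable, and
\[
 \Area U(x,r)\le(3-\delta)\pi r^2,
\]
then
\begin{equation}\label{eq:main}
 \min\left\{\int_{U(x,\epsilon r)}e_+\,dA,\ \int_{U(x,\epsilon r)}e_-\,dA\right\}\le C .
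\end{equation}
In $\R^4$ there is no restriction on $r$.
\end{theorem}

\noindent\textit{Necessity of the minimum and of stability.}
The curves $\{w^2=t(z^n-t)\}\subset\C^2$ are smooth for $t\neq0$ and converge to twice the $z$-axis as $t\to0$. They are double covers of this axis with $n$ branch points tending to the origin. By Gauss--Bonnet, $\int|\II|^2\,dA$ over any fixed ball about the origin tends to $4\pi n$. Thus the larger integral in \eqref{eq:main} has no bound. Scherk's singly periodic surface in $\R^3\subset\R^4$ has area ratios at most two, infinite total curvature, and $e_+=e_-$. Its rescalings show that stability is needed.

\begin{theorem}\label{thm:compact}
Let $F_k$ be proper stable minimal immersions of oriented surfaces into an open subset of $M$, converging as varifolds to $V$. Let $p\in\supp V$ have density less than three. Then near $p$ the varifold $V$ is one of the following:
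\begin{enumerate}
\item a smooth minimal disk, or the sum of two distinct smooth minimal disks through $p$;
\item a minimal disk of multiplicity one with a simple branch point at $p$;
\item a smooth minimal disk with multiplicity two.
\end{enumerate}
In the first two cases $\int_{F_k^{-1}(B_s(p))}|\II|^2\,dA$ is bounded along a subsequence, for some $s>0$.
\end{theorem}

The curves above, with $n\to\infty$ and $t\to0$ quickly, show that the last assertion fails in the third case.

\begin{corollary}\label{cor:index}
Suppose instead that the $F_k$ have Morse index at most $I$. Then the description of $V$ in Theorem~\ref{thm:compact} holds at all but at most $I$ points of density less than three.
\end{corollary}

\begin{remark}[What remains open]
We do not solve the problem at densities three and higher. The last step of the proof uses that two vectors in $\C^2$ with coordinate sum zero have nonzero bilinear pairing unless one of them vanishes. This fails in $\C^3$. We also need the sign of the ambient curvature, because the normal field in Lemma~\ref{lem:local} has no uniform $L^2$ bound.
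\end{remark}

To prove Theorem~\ref{thm:main} we rescale at the smallest scale on which both Gauss maps vary. Section~\ref{sec:blowup} shows that the limit is a double plane. The two Gauss maps degenerate over disjoint closed subsets of this plane, about which nothing further is known. The canonical bundle of $\Sigma$ is the product of two spinor line bundles. In Section~\ref{sec:double}, each closed set gives a section of one of them that has a prescribed pole and is square integrable at infinity. The trace of their product is a meromorphic function on $\C$ with at most two simple poles, and it is integrable at infinity. It must vanish, which gives the contradiction.

The closest compactness theorem is that of Wickramasekera~\cite{Wick} for immersed stable hypersurfaces of multiplicity at most two. In higher codimension, area-minimizing surfaces are branched immersions by Chang~\cite{Chang} and De Lellis, Spadaro and Spolaor~\cite{DSS}. Entire stable surfaces in $\R^4$ with quadratic area growth are classified in \cite{EFM}. For general stationary integral $2$-varifolds in Euclidean space, \cite{OAI} bounds the dimension of the singular set by one, and \cite{BMW} proves regularity near a double plane under an additional topological hypothesis. The spinor line bundles, and the use of Hahn--Banach to turn stability into a square-integrable section, come from \cite[\S\S2--3]{LWZ}. The constants there depend on the surface near a point where both Gauss maps vary, and need not stay bounded along our sequences. The total curvature bound in Section~\ref{sec:compact} uses the angular form of Zhang~\cite{Zhang}.

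\section{Spinor lines and twistor lifts}\label{sec:spin}
In a holomorphic coordinate $\zeta=x_1+ix_2$ on $\Sigma$ we normalize $|\db s|^2dA=|\nabla_{\bar\zeta}s|^2dx_1dx_2$, and similarly for $\partial s$. Unlabelled norms $\|\cdot\|$ are $L^2$ norms. Hermitian products are linear in the first entry. For a compactly supported complex function $h$, Stokes' theorem gives
\begin{equation}\label{eq:dd}
 \|\partial h\|=\|\db h\|.
\end{equation}

\subsection{The second variation}
Over a small geodesic ball write $TM\otimes\C=S_+\otimes S_-$, where $S_\pm$ are the half-spinor bundles. The null vector $F_\zeta$ spans $L_+\otimes L_-$ for line subbundles $L_\pm\subset F^*S_\pm$. These are holomorphic, since minimality reads $\nabla_{\bar\zeta}F_\zeta=0$. The line $L_\pm$ determines $J_\pm$, and $e_\pm\,dA=|(\nabla_\zeta a)^\perp|^2dx_1dx_2$ for a unit section $a$ of $L_\pm$. Put $\cA=L_+^*$ and $\cB=L_-^*$. The canonical bundle and the complexified normal bundle are
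\[
 K_\Sigma=\cA\otimes\cB,\qquad N\Sigma\otimes\C=\cL\oplus\bar\cL,\qquad
 \cL=L_+^\perp\otimes L_-=\cA\otimes\cB^*.
\]
We write $\bar f\in\cB^*$ for the metric dual of $f\in\cB$.

For a compactly supported complex normal field $s$, let $4Q(s)$ be the sum of the second variations along its real and imaginary parts. Then \cite{Micallef}, \cite[\S2.1]{LW}
\[
 Q(s)=\int\bigl(|\nabla^\perp_{\bar\zeta}s|^2-|(\nabla_\zeta s)^\top|^2
      -R(F_\zeta,s,F_{\bar\zeta},\bar s)\bigr)\,dx_1dx_2 .
\]
If $s\in\cL$, the middle term is $e_-|s|^2dA$, and $F_\zeta$ and $s$ lie in the totally isotropic plane $S_+\otimes L_-$. The same holds on $\bar\cL$ with the signs exchanged, and $Q(\bar s)=Q(s)$. Hence for sections of $\cL$
\begin{equation}\label{eq:Q}
 Q(s)=\|\db s\|^2-\int q_-|s|^2\,dA=\|\partial s\|^2-\int q_+|s|^2\,dA,
 \qquad 0\le q_\pm\le e_\pm+C|R| .
\end{equation}
We use $Q(s,t)$ for the associated Hermitian form. On a stable surface it satisfies the Cauchy--Schwarz inequality. If $\theta_\pm$ are real functions with $\theta_+^2+\theta_-^2=1$, expanding gives
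\begin{equation}\label{eq:partition}
 Q(s)=Q(\theta_+s)+Q(\theta_-s)-\int\bigl(|\db\theta_+|^2+|\db\theta_-|^2\bigr)|s|^2\,dA .
\end{equation}
Reversing the orientation of $M$ exchanges the two signs, and exchanges $\cA$ with $\cB$. Every statement below has a counterpart under this symmetry.

\subsection{Two interior estimates}
Choose radially parallel unitary frames of $S_+^*$ and $S_-^*$. Let $\kappa$ bound their covariant derivatives and the curvature of $g$. The frames restrict to sections $\sigma,\sigma'$ of $\cA$ and $\tau,\tau'$ of $\cB$. The Gauss maps become
\[
 \gamma_+=[\sigma:\sigma'],\qquad\gamma_-=[\tau:\tau'].
\]
Since $L_-$ is holomorphic, we have
\begin{equation}\label{eq:frames}
 |\tau|^2+|\tau'|^2=1,\qquad |\db\tau|+|\db\tau'|\le C\kappa,\qquad
 |\partial\tau|\le\sqrt{e_-}+C\kappa,
\end{equation}
and $|\tau\,\partial\tau'-\tau'\partial\tau|=\sqrt{e_-}+O(\kappa)$.

\begin{lemma}\label{lem:energy}
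If $h$ has compact support and $|\tau|\ge\frac12$ on $\supp h$, then
\[
 \int e_-|h|^2\,dA\le C\sup_{\supp h}|\tau'|^2\,\|\db h\|^2+C\kappa^2\|h\|^2 .
\]
\end{lemma}
\begin{proof}
The function $\mu=\tau'/\tau$ satisfies $|\db\mu|\le C\kappa$ and $e_-\le C(|\partial\mu|^2+\kappa^2)$. Applying \eqref{eq:dd} to $h\mu$ and to $h$ gives
$\|h\,\partial\mu\|\le2\sup_{\supp h}|\mu|\,\|\db h\|+C\kappa\|h\|$.
\end{proof}

In the next two lemmas, $F_k:\Sigma_k\to(O,g_k)$ are proper minimal immersions of uniformly bounded area into a bounded coordinate domain. The metrics and the frames converge smoothly.

\begin{lemma}\label{lem:sup}
Let $h$ be a smooth function on $\Sigma_k$ with $|\db h|\le|h|+c$, where $c\ge0$ is a constant. Over a compact subset of $O$, both $\sup|h|$ and $\|dh\|$ are at most $C(\|h\|_{L^2(\Sigma_k)}+c)$, with $C$ independent of $k$.
\end{lemma}
\begin{proof}
Put $m=\max\{|h|,c\}$. For a cutoff $\varphi\geq0$ and an integer $n\ge1$, equation \eqref{eq:dd} applied to $\varphi h^n$ gives
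\[
 \|\varphi\,d(m^n)\|\le\|\varphi\,d(h^n)\|\le Cn\|(\varphi+|d\varphi|)m^n\| .
\]
The case $n=1$ bounds $dh$. Moser iteration over $n=2^j$, with the Sobolev inequality for minimal surfaces in small balls \cite{HS}, bounds $m$.
\end{proof}

\subsection{Limits when one Gauss map is controlled}
The structure $J_+$ lifts $F$ to the twistor space $Z_+\to M$. By Eells and Salamon~\cite{ES}, $Z_+$ has an almost Hermitian structure whose pseudoholomorphic curves, other than those contained in fibers, are exactly the lifts of branched minimal surfaces. The area form of the lift is $(1+ce_+)\,dA$ for a constant $c>0$.

A pseudoholomorphic curve is semicalibrated by the fundamental form. We use the regularity theorem of \cite{DSS}; see also \cite{DW}. It implies that an integral $2$-cycle semicalibrated by the fundamental form of a smooth almost Hermitian manifold is, near each point, a finite sum of pseudoholomorphic disks with positive integer multiplicities.

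\begin{lemma}\label{lem:lift}
Suppose that $|\sigma|\ge\frac12$ on every $\Sigma_k$. A subsequence of the lifts to $Z_+$ converges to a locally finite sum of lifts of branched minimal surfaces. The convergence holds as currents, as varifolds, and locally in Hausdorff distance. It is smooth near embedded points of multiplicity one. The $F_k$ converge as currents and varifolds to the sum of these minimal surfaces.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:energy} the lifts have locally bounded area, so a subsequence converges to an integral cycle. Their areas are integrals of the fundamental forms. The limit is therefore semicalibrated, and the area measures converge to its mass measure. Pseudoholomorphic curves have bounded mean curvature. Allard's compactness theorem, the monotonicity formula and Allard's regularity theorem \cite{Allard} give the remaining modes of convergence. A limiting curve in a fiber would be the whole fiber, which $|\sigma|\ge\frac12$ excludes. Projecting to $O$ proves the last assertion.
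\end{proof}

\section{Reduction to a double plane}\label{sec:blowup}
Call $U(x,s)$ \emph{polarized} if, for one choice of sign, $J_\pm(y)$ is within angle $1/10$ of $J_\pm(x)$ for all $y\in U(x,s)$. The comparison uses radial parallel transport from $F(x)$.

\begin{proposition}\label{prop:polar}
There are $r_0,\epsilon>0$, depending only on $(M,g,\delta)$, such that $U(x,2\epsilon r)$ is polarized under the hypotheses of Theorem~\ref{thm:main}.
\end{proposition}

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:energy} with a radial cutoff, since monotonicity bounds the area of $U(x,2\epsilon r)$ by $C\epsilon^2r^2$. In $\R^4$ the statement is invariant under scaling. We prove the proposition by contradiction in this section and the next.

\subsection{Choice of scale}
Let $\rho(y)>0$ be the supremum of the radii $s$ for which $U(y,s)$ is polarized. If the proposition fails, there are surfaces $U(x_k,r_k)$ satisfying the hypotheses with $r_k\to0$ and $\rho(x_k)\le r_k/k$. Put $s_k=r_k/\sqrt k$ and $d_k(y)=s_k-\operatorname{dist}(F_k(y),F_k(x_k))$. The function $d_k/\rho$ is bounded on $U(x_k,s_k)$. Choose $y_k$ where it is at least half its supremum. Then $d_k(y_k)/\rho(y_k)\to\infty$, and $\rho\ge\rho(y_k)/4$ on $\Sigma_k=U(y_k,d_k(y_k)/2)$.

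Rescale so that $\rho(y_k)=1$, and use normal coordinates and radial frames centered at $F_k(y_k)$. We obtain proper stable immersions $F_k:\Sigma_k\to(B_{R_k},g_k)$ with $R_k\to\infty$. The metrics converge smoothly to the Euclidean metric, and $\kappa\to0$ on compact sets. By monotonicity, the area ratios about the origin are at most $3-\delta/2$. Moreover,
\begin{equation}\label{eq:scale}
 U(y,\tfrac15)\text{ is polarized for every }y\in\Sigma_k,\qquad
 U(y_k,2)\text{ is not polarized}.
\end{equation}
In particular, neither Gauss map converges uniformly to a constant on $U(y_k,2)$ along any subsequence. From now on we pass to subsequences without relabelling.

\subsection{The limit varifold}
\begin{lemma}\label{lem:plane}
The $F_k$ converge, as currents and as varifolds, to twice an oriented plane $\Pi$.
\end{lemma}
\begin{proof}
Let $V$ be the varifold limit. Its density at infinity is less than three. For $q\in\R^4$, only boundedly many components of $F_k^{-1}(B_{1/10}(q))$ meet $B_{1/20}(q)$, and each lies in a polarized set $U(y,\frac15)$. Lemma~\ref{lem:lift} applies to each of them, after a constant change of frame. Thus $V=\sum m_iV_i$, where the $V_i$ are distinct connected proper branched minimal surfaces with generically injective parametrizations.

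We first show that $V$ is the sum of two planes, possibly equal. Suppose that some $m_i\ge2$. Then $V=2V_i$, and $V_i$ has density at infinity less than $3/2$. The link of a tangent cone at infinity is a geodesic net, whose vertices would have density at least $3/2$ \cite{AA}. So the link is a great circle, and $V_i$ is a plane by monotonicity.

Suppose that every $m_i=1$. By Lemma~\ref{lem:lift}, the immersions converge smoothly away from a discrete subset of the domain of each $V_i$. The punctured domains are therefore oriented and stable. They are parabolic, by quadratic area growth. Micallef's theorem~\cite{Micallef} shows that each $V_i$ is holomorphic for some orthogonal complex structure. Completeness is not needed here: one applies \cite[Lemmas~3.1 and~4.1]{LWZ} to $\sigma$ and $\sigma'$ multiplied by cutoffs of vanishing energy. By Stoll's theorem~\cite{Stoll}, $V_i$ is algebraic. The density of $V$ at infinity is thus an integer, and is at most two. If $V$ has no point of density two, the convergence is smooth and $U(y_k,2)$ converges into a single $V_i$. This contradicts \eqref{eq:scale}. Otherwise monotonicity makes $V$ a cone, and hence a sum of two planes.

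Write $V=\Pi_1+\Pi_2$. The lift of an oriented plane has constant Gauss map. Apply Lemma~\ref{lem:lift} to $U(y'_k,\frac15)$, where $F_k(y'_k)$ is any bounded sequence. Hausdorff convergence and the connectedness of $U(y'_k,\frac1{10})$ show that, along a subsequence,
\begin{equation}\label{eq:constant}
 \text{one of $\gamma_\pm$ converges uniformly to a constant on }U(y'_k,\tfrac1{10}).
\end{equation}

If the curvature were locally bounded, the connected set $U(y_k,2)$ would converge smoothly into one oriented plane, contradicting \eqref{eq:scale}. So we may choose $y'_k$ with $|\II|(y'_k)\to\infty$. By Allard's theorem, the limit of $U(y'_k,\frac1{10})$ contains a disk from each of $\Pi_1$ and $\Pi_2$. By \eqref{eq:constant}, both oriented disks are complex for the same complex structure. If the planes are distinct, they meet only at $\lim F_k(y'_k)$. Near this point $\Sigma_k$ coincides with $U(y'_k,\frac1{10})$, and elsewhere the convergence is smooth. One Gauss map then converges locally uniformly to a constant on $\Sigma_k$, again contradicting \eqref{eq:scale}. Hence the planes coincide and the disks have the same orientation. The constancy theorem identifies the limit current.
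\end{proof}

\subsection{The two singular sets}
Choose the frames so that $|\sigma|=|\tau|=1$ on $\Pi$. The tensor product of the first members of the two frames at the origin is a complex-valued linear function $z$ on $\R^4$. After normalization, it identifies $\Pi$ isometrically with $\C$. Since $F_{\bar\zeta}$ spans $L_+^\perp\otimes L_-^\perp$, we have, uniformly over compact sets,
\begin{equation}\label{eq:z}
 \partial z=\sigma\tau+o(1),\qquad |\db z|\le C|\sigma'|\,|\tau'|+o(1).
\end{equation}
Decreasing $R_k$, we may truncate $\Sigma_k$ so that it lies within distance one of $\Pi$ and $z:\Sigma_k\to\{|z|<R_k\}$ is proper. For $D\subset\C$ put $\Sigma_k(D)=z^{-1}(D)$. We write $D_s(q)$ for a disk in $\C$.

We may assume that the graphs of $\gamma_\pm$ converge locally in Hausdorff distance. Let $X_+^\circ$ be the set of $q\in\C$ for which there are $y'_k\in\Sigma_k$ with $z(y'_k)\to q$ and $\lim|\sigma'(y'_k)|>0$. Define $X_-^\circ$ using $\tau'$. Let $X_\pm$ be the closures, and put $X=X_+\cup X_-$. Thus $\sigma'\to0$ locally uniformly off $X_+$, and $\tau'\to0$ locally uniformly off $X_-$.

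\begin{lemma}\label{lem:sets}
The sets $X_\pm$ are nonempty and at distance at least $1/10$ from each other. If $q\in X_\pm^\circ$ and $s>0$, then $\Sigma_k(D_{s/2}(q))$ lies in one component of $\Sigma_k(D_{2s}(q))$ for large $k$.
\end{lemma}
\begin{proof}
Both sets are nonempty by \eqref{eq:scale}. Let $q\in X_+^\circ$, with $y'_k$ as in the definition. If $U(y'_k,s)$ converged with multiplicity one along a subsequence, it would converge smoothly with the orientation of $\Pi$, and $\sigma'(y'_k)$ would tend to zero. It therefore has multiplicity two in the limit. By monotonicity it contains $\Sigma_k(D_{s'}(q))$ for each $s'<s$ and large $k$. This proves the last assertion. Along every subsequence, the map in \eqref{eq:constant} must be $\gamma_-$, and its limit is the value on $\Pi$. Hence $D_{1/10}(q)$ is disjoint from $X_-$.
\end{proof}

By \eqref{eq:z} and the disjointness of $X_\pm$,
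\begin{equation}\label{eq:zhol}
 \db z\longrightarrow0\quad\text{uniformly over every compact subset of }\C .
\end{equation}
Off $X$ the tangent planes converge to $\Pi$, so $\Sigma_k$ consists locally of two graphs that converge smoothly. A diagonal subsequence converges to an unbranched double cover $S\to\C\setminus X$. For a function $h$ on $S$ with local values $h_1,h_2$, put $\tr h=h_1+h_2$. We call $h$ \emph{odd} if $\tr h=0$.

\section{Meromorphic spinors over the double plane}\label{sec:double}
The sets $X_\pm$ may have interior points, and the genus of $\Sigma_k$ over them may be unbounded. We pass information across them using traces. Fixed nonzero numerical factors in the pairings between forms are suppressed.

\subsection{The discriminant of a holomorphic function}
\begin{lemma}\label{lem:disc}
Let $D$ be a disk, and let $h_k$ be smooth functions on $\Sigma_k(D)$ with $\|h_k\|\le C$ and $|\db h_k|\le o(1)|h_k|$. A subsequence converges locally uniformly over $D\setminus X$ to a holomorphic function $h$. There is a holomorphic function $\mathfrak d$ on $D$ that equals $(h_1-h_2)^2$ on $D\setminus X$ and vanishes on $D\cap X$.
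\end{lemma}
\begin{proof}
Lemma~\ref{lem:sup} bounds $\sup|h_k|$ and $\|dh_k\|$ over compact subsets of $D$. Convergence off $X$ follows from elliptic estimates. For $n=1,2$, let $p_{n,k}$ be the sum of $h_k^n$ over the fibers of $z$, each point counted with the sign of the Jacobian. These functions are locally bounded in $L^1$. For $\chi\in C_c^\infty(D)$,
\[
 \int_Dp_{n,k}\,d\chi\wedge dz=-\int_{\Sigma_k}\chi(z)\,d(h_k^n)\wedge dz .
\]
The same identity holds with $d\bar z$, so $p_{n,k}$ is locally bounded in $BV$. Also
\[
 d(h_k^n)\wedge dz=\partial(h_k^n)\wedge\db z+\db(h_k^n)\wedge\partial z,
\]
which tends to zero locally in $L^1$ by \eqref{eq:zhol}. A subsequence of $p_{n,k}$ thus converges locally in $L^1$ to a holomorphic function $p_n$. Set
\[
 P(z,t)=t^2-p_1t+\tfrac12(p_1^2-p_2),\qquad \mathfrak d=2p_2-p_1^2 .
\]
Then $\mathfrak d$ is the discriminant of $P$, and it equals $(h_1-h_2)^2$ off $X$.

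The map $z$ has degree two, and the area of $\Sigma_k(D)$ tends to twice that of $D$. So outside a subset of $\Sigma_k(D)$ of area $o(1)$, the fibers consist of exactly two points, at both of which the Jacobian is at least $1/2$. On such a fiber the values of $h_k$ are the roots of the polynomial formed from $p_{1,k}$ and $p_{2,k}$. Hence $P(z,h_k)\to0$ in measure, and locally in $L^2$. Since $\db P(z,h_k)\to0$ locally uniformly, Lemma~\ref{lem:sup} shows that $P(z,h_k)\to0$ locally uniformly.

Suppose that $\mathfrak d(q)\ne0$ at some $q\in X_\pm^\circ\cap D$. Near $q$ the polynomial $P$ has two holomorphic roots $t_1,t_2$ with disjoint closed ranges. By the connectedness in Lemma~\ref{lem:sets}, a subsequence of $h_k$ is uniformly within $o(1)$ of one root, say $t_1$, over a smaller disk. This gives $p_1=2t_1$, whereas $p_1=t_1+t_2$. Thus $\mathfrak d$ vanishes on $X_\pm^\circ\cap D$, and by continuity on $X\cap D$.
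\end{proof}

\subsection{A local normal field}
Take any segment from $X_+$ to $X_-$. Let $p'$ be its first point in $X_-$, and $p$ its last point in $X_+$ before $p'$. The open segment $(p,p')$ lies in one component $G$ of $\C\setminus X$. Put $D=D_{1/40}(p)$ and $D'=D_{1/40}(p')$.

If $p$ is isolated in $X_+$, let $a=p$. Otherwise let $a$ be any point of $(p,p')\cap D$. In both cases there is a disk $E\subset D$ centered at $a$ with $E\setminus\{a\}\subset G$. Put $\nu=\frac12$ if $S$ is connected over $E\setminus\{a\}$, and $\nu=1$ otherwise. Over this punctured disk choose an odd holomorphic function $\psi$ with $\psi^2=(z-a)^{-2\nu}$.

For every limit $h$ given by Lemma~\ref{lem:disc} on $D$,
\begin{equation}\label{eq:regular}
 \tr(\psi h)\text{ extends holomorphically to }E .
\end{equation}
Indeed, its square is $(z-a)^{-2\nu}\mathfrak d$. If $p$ is not isolated, the zeros of $\mathfrak d$ accumulate and $\mathfrak d\equiv0$. If $p$ is isolated, then $\mathfrak d(a)=0$ and the square has at most a simple pole. A single-valued function with such a square is regular.

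Choose $\varphi\in C_c^\infty(E)$ equal to one near $a$. Over $\supp d\varphi$ we identify $\Sigma_k$ with $S$ and define an $\cL$-valued $(0,1)$-form by
\[
 \beta_k=\varphi_{\bar z}\,\psi\,\frac\sigma\tau\otimes\overline{\partial z}.
\]
We extend it by zero. Its $L^2$ norm is bounded.

\begin{lemma}\label{lem:local}
There are smooth sections $t_k$ of $\cL$, compactly supported in $\Sigma_k(D)$, with $\|\db t_k-\beta_k\|\to0$. They satisfy
\begin{equation}\label{eq:local}
 0\le Q(t_k)\le C,\qquad\int q_-|t_k|^2\,dA\le C .
\end{equation}
\end{lemma}
\begin{proof}
The annihilator of the forms $\db t$ consists of the $L^2$ holomorphic sections of $K_\Sigma\otimes\cL^*=\cB^2$ on $\Sigma_k(D)$. It suffices to show that the pairing of $\beta_k$ with any sequence of such sections of norm one tends to zero. Since $|\tau|\to1$ uniformly over $D$, we can write the sections as $h_k\tau^2$. By \eqref{eq:frames}, Lemma~\ref{lem:disc} applies to $h_k$. Every subsequential limit of the pairing is then of the form $\int_E\varphi_{\bar z}\tr(\psi h)$, which is zero by \eqref{eq:regular}. Finally, the two quantities in \eqref{eq:local} are nonnegative, and their sum is $\|\db t_k\|^2$.
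\end{proof}

\subsection{Global normal fields}
We next turn sections of $\cB$ into normal fields. For $f\in C_c^\infty(\Sigma_k,\cB)$ put
\[
 \db_*f=\begin{cases}\sigma\,\db(f/\sigma)&\text{over }D',\\ \db f&\text{elsewhere},\end{cases}
 \qquad N(f)^2=\|\db_*f\|^2+\|f\|^2_{L^2(\Sigma_k\setminus\Sigma_k(D'))}.
\]
The operators $\db_*$ and $\db$ differ by a term of order zero and size $O(\kappa)$. In $\R^4$ they agree. In general, the modification ensures that the dual section constructed below satisfies an exact equation over $D'$.

Choose smooth functions $\theta_\pm\geq0$ of $z$ with $\theta_+^2+\theta_-^2=1$, such that $\theta_+=0$ near $X_+\cup\overline D$ and $\theta_-=0$ near $X_-\cup\overline{D'}$. Define
\[
 s_f=\bigl(\theta_-^2+\theta_+^2|\sigma|^{-2}\bigr)\sigma\bar f\in C_c^\infty(\Sigma_k,\cL).
\]
Thus $s_f=\sigma\bar f$ where $\theta_+=0$, and $s_f=\overline{f/\sigma}$ where $\theta_-=0$.

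\begin{lemma}\label{lem:global}
If $R_k\to\infty$ slowly enough, then $s_f$ is defined and, uniformly in $f$,
\begin{align}
 Q(s_f)&\le\|\db_*f\|^2+o(1)N(f)^2,\label{eq:diag}\\
 Q(t_k,s_f)&=\int\langle\beta_k,\sigma\,\overline{\partial f}\rangle\,dA+o(1)N(f).\label{eq:mixed}
\end{align}
\end{lemma}
\begin{proof}
By a diagonal choice of $R_k$, it is enough to treat sections supported over a fixed disk. There $|\tau|\to1$ uniformly on $\supp\theta_-$, and $|\sigma|\to1$ uniformly on $\supp\theta_+$. Write $N=N(f)$. Since $\theta_-$ vanishes over $D'$, we have $\|\theta_-f\|+\|\db(\theta_-f)\|\le CN$. Lemma~\ref{lem:energy}, applied to $h=\theta_-f/\tau$, gives
\begin{equation}\label{eq:small}
 \int(e_-+q_-)|\theta_-f|^2\,dA=o(1)N^2 .
\end{equation}
In particular $\|h\,\partial\tau\|=o(1)N$ by \eqref{eq:frames}. Equation \eqref{eq:dd} for $h$ now yields
\begin{equation}\label{eq:swap}
 \|\partial(\theta_-f)\|=\|\db_*(\theta_-f)\|+o(1)N .
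\end{equation}

The support of $\theta_+\theta_-$ avoids $X\cup\overline{D'}$. Near it $|\sigma|\to1$ in $C^1$, and $N$ controls the $W^{1,2}$ norm of $f$. With an error $o(1)N$ in $W^{1,2}$, we may therefore replace $\theta_-s_f$ by $\theta_-\sigma\bar f$, and $\theta_+s_f$ by $\theta_+\overline{f/\sigma}$. Use the first expression in \eqref{eq:Q} for the former field and the second for the latter. With \eqref{eq:swap} this gives
\begin{align*}
 Q(\theta_-s_f)&\le\|\db(\theta_-s_f)\|^2\le\|\db_*(\theta_-f)\|^2+o(1)N^2,\\
 Q(\theta_+s_f)&\le\|\partial(\theta_+s_f)\|^2=\|\db_*(\theta_+f)\|^2+o(1)N^2 .
\end{align*}
The form $\|\db_*f\|^2$ also satisfies \eqref{eq:partition}, and $|s_f|=(1+o(1))|f|$ on $\supp d\theta_\pm$. Adding the two estimates proves \eqref{eq:diag}.

Over $D$ we have $\db s_f=\sigma\,\overline{\partial f}+O(\kappa)|f|$. Its norm there is at most $CN$ by \eqref{eq:swap}. In
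\[
 Q(t_k,s_f)=\int\langle\db t_k,\db s_f\rangle\,dA-\int q_-\langle t_k,s_f\rangle\,dA,
\]
the last integral is $o(1)N$ by \eqref{eq:local} and \eqref{eq:small}. Replacing $\db t_k$ by $\beta_k$ proves \eqref{eq:mixed}.
\end{proof}

\subsection{A section with a prescribed pole}
Let $\ell_k(f)$ be the integral in \eqref{eq:mixed}. It is complex linear in $f$. Stability gives $|Q(t_k,s_f)|^2\le Q(t_k)Q(s_f)$, so
\[
 |\ell_k(f)|\le C\|\db_*f\|+o(1)\|f\|_{L^2(\Sigma_k\setminus\Sigma_k(D'))}.
\]
Since $K_\Sigma\otimes\cB^*=\cA$, Hahn--Banach provides sections $\eta_k$ of $\cA$ and $\xi_k$ of $\cB$ with
\begin{equation}\label{eq:dual}
 \ell_k(f)=\int\eta_k\wedge\db_*f+\int\langle f,\xi_k\rangle\,dA,\qquad
 \|\eta_k\|\le C,\qquad\|\xi_k\|\to0 .
\end{equation}
The norms are over all of $\Sigma_k$, and $\xi_k=0$ over $D'$. Thus $\db\eta_k\to0$ locally in $L^2$ away from $\supp d\varphi$, and $\sigma\eta_k$ is holomorphic over $D'$.

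Off $X$, elliptic estimates show that a subsequence of $\eta_k/\sigma$ converges locally in $L^2$ to a function $\eta\in L^2(S)$. Taking $f=h\tau$ with $h\in C_c^\infty(S)$ in \eqref{eq:dual} gives $\int\eta\,h_{\bar z}=\int\varphi_{\bar z}\psi\,h_z$. That is, $\eta_{\bar z}=(\varphi_{\bar z}\psi)_z$. Consequently
\begin{equation}\label{eq:u}
 u=\eta-(\varphi\psi)_z
\end{equation}
is holomorphic on $S$ away from the fiber over $a$. It is not identically zero over $G$, because $\psi_z$ is not square integrable near $a$.

\begin{lemma}\label{lem:odd}
The function $u$ is odd.
\end{lemma}
\begin{proof}
Consider the functionals $\chi\mapsto\int\chi(z)\,\eta_k\tau\wedge\overline{\partial z}$ on $C_c(\C)$. By \eqref{eq:dual} and varifold convergence, a subsequential limit is given by a function $m\in L^2(\C)$. Off $X$ it equals $\tr\eta$. For smooth $\chi$, take $f=\chi(z)\tau$ in \eqref{eq:dual}. By \eqref{eq:zhol}, $\db_*f=\chi_{\bar z}\tau\,\overline{\partial z}+o(1)$ uniformly. Also $\ell_k(f)\to\int\varphi_{\bar z}\chi_z\tr\psi=0$. So $m$ is an entire function in $L^2(\C)$, and $m=0$. Hence $\eta$ is odd, and so is $u$.
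\end{proof}

\subsection{The trace of the product}
Repeat the construction at $p'$ with the signs exchanged. We obtain $a',E',\nu',\varphi',\psi'$, sections $\eta'_k$ of $\cB$, and a limit $\eta'$ of $\eta'_k/\tau$. The function $v=\eta'-(\varphi'\psi')_z$ is odd, is holomorphic away from the fiber over $a'$, and is not identically zero over $G$.

The $(1,0)$-forms $\eta_k\eta'_k$ are bounded in $L^1$. A subsequence of the measures
\[
 \chi\longmapsto\int\chi(z)\,\eta_k\eta'_k\wedge d\bar z
\]
therefore converges weakly to a finite complex measure $T$ on $\C$. Off $X$ it has density $\tr(\eta\eta')$. Let $\chi$ be smooth, with compact support disjoint from $\supp d\varphi\cup\supp d\varphi'$. Stokes' theorem gives
\[
 \int\chi_{\bar z}\,\eta_k\eta'_k\wedge d\bar z
 =\int\chi\,\db(\eta_k\eta'_k)-\int\chi_z\,\eta_k\eta'_k\wedge\db z .
\]
Both terms on the right tend to zero, by \eqref{eq:dual} and \eqref{eq:zhol}. Thus $T$ is a holomorphic function away from $\supp d\varphi\cup\supp d\varphi'$, and in particular across $X$.

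The disks $E,E'$ are disjoint, and they meet $X$ at most in their centers. On $\C\setminus\{a,a'\}$ put
\[
 \widetilde T=T-\tr\bigl((\varphi\psi)_z\,\eta'\bigr)-\tr\bigl(\eta\,(\varphi'\psi')_z\bigr).
\]
This equals $T$ outside $\supp\varphi\cup\supp\varphi'$, and equals $\tr(uv)$ off $X$. Hence it is holomorphic on $\C\setminus\{a,a'\}$ and integrable near infinity.

Since $\tau\eta'_k$ is holomorphic over $D$, Lemma~\ref{lem:disc} applies to $\eta'_k/\tau$. Near $a$ we have
\[
 \widetilde T=T+\frac{\nu\tr(\psi\eta')}{z-a},
\]
which has at most a simple pole by \eqref{eq:regular}. The same holds at $a'$. A holomorphic function integrable near infinity is $O(|z|^{-3})$. So $(z-a)(z-a')\widetilde T$ is entire and tends to zero at infinity, and $\widetilde T=0$.

Both $u$ and $v$ are odd, so $0=\tr(uv)=2u_1v_1$. The single-valued holomorphic functions $u^2$ and $v^2$ on the connected set $G\setminus\{a,a'\}$ therefore have product zero. Neither is identically zero. This contradiction proves Proposition~\ref{prop:polar} and Theorem~\ref{thm:main}.

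\section{Compactness and total curvature}\label{sec:compact}
\subsection{The structure of the limit}
Let $F_k$, $V$ and $p$ be as in Theorem~\ref{thm:compact}. There are $\delta>0$, $r\le r_0$ and a neighborhood of $p$ such that, for large $k$, the hypotheses of Theorem~\ref{thm:main} hold whenever $F_k(x)$ lies in that neighborhood. Take $s_0$ much smaller than $\epsilon r$. By Proposition~\ref{prop:polar}, each component of $F_k^{-1}(B_{2s_0}(p))$ that meets $B_{s_0}(p)$ lies in a polarized set. The number of these components is bounded, and Lemma~\ref{lem:lift} applies to each. Near $p$, the varifold $V$ is thus a finite sum of distinct, generically injective, branched minimal disks through $p$. If they have multiplicities $m_i$ and branch orders $b_i$, the density is $\sum m_i(1+b_i)<3$. This gives the list in Theorem~\ref{thm:compact}.

\begin{proof}[Proof of Corollary~\ref{cor:index}]
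Suppose the description fails at $I+1$ points of density less than three, and choose disjoint neighborhoods of them. Each $F_k$ is stable over at least one of these neighborhoods. One neighborhood serves for infinitely many $k$, and the description then holds at the corresponding point.
\end{proof}

\subsection{The Euler characteristic at multiplicity one}
Suppose that $V$ is as in (1) or (2). Fix one of the sequences of components above, and let $Z$ be the twistor space in which its lifts converge. The limit has multiplicity one. Choose $s$ so small that over $\overline B_{3s}(p)\setminus B_s(p)$ the limiting curve is embedded, and its projection is unbranched and transverse to $\partial B_{3s}(p)$. The lifts converge smoothly as embeddings over this shell. Let $C_k$ be the part of the component over $\overline B_{3s}(p)$. It is an immersed pseudoholomorphic curve in $Z$ of bounded area. It has no closed components and is embedded near its boundary. Hence it is simple, and has finitely many double points \cite{MW}.

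Let $d\mu$ be the area form of $C_k$ in $Z$, and let $\Omega$ be the sum of its two pullbacks to $C_k\times C_k$. We use the construction in \cite[\S\S2--3]{Zhang}, which is local on the curve. It gives a constant $\Lambda$, depending only on $Z$, and a one-form $\alpha$ on the complement of the diagonal in $C_k\times C_k$, with three properties.
\begin{enumerate}
\item[(a)] Outside arbitrarily small neighborhoods of the double point pairs, $\alpha$ is the pullback of a fixed smooth form on the complement of the diagonal in $Z\times Z$.
\item[(b)] The four-form $(d\alpha+\Lambda\Omega)^2$ is nonnegative.
\item[(c)] In polar coordinates, $\alpha$ extends smoothly to the circle bundle of $TC_k$ along the diagonal. There it restricts to a connection, with Euler form $\mathcal E$.
\end{enumerate}

Choose a cutoff $\chi_0\geq0$ on $M$, supported in $B_{3s}(p)$ and equal to one on $B_{2s}(p)$. Put $w(x,y)=\chi_0(F_k(x))\chi_0(F_k(y))$. Apply Stokes' theorem outside a shrinking tube about the diagonal, with the orientations of \cite[\S3.3]{Zhang}. This gives
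\begin{align*}
 0\le\int w\,(d\alpha+\Lambda\Omega)^2
 ={}&4\pi^2\int_{C_k}\chi_0^2\,\mathcal E-8\pi\Lambda\int_{C_k}\chi_0^2\,d\mu\\
 &+\Lambda^2\int w\,\Omega^2-\int dw\wedge\alpha\wedge(d\alpha+2\Lambda\Omega).
\end{align*}
The second and third terms on the right are controlled by the area. On $\supp dw$, one of the two points lies over a compact subset of the open shell. If the other point is nearby in $Z$, the integrand converges smoothly in polar coordinates. If it is at a definite distance, (a) and the area bound control the integral. So the last term is bounded as well.

It follows that $\int\chi_0^2\,\mathcal E$ is bounded below. The connections converge over the shell, so this integral differs from the Euler characteristic of $C_k$ by a bounded amount. Now apply Gauss--Bonnet to the metric $F_k^*g$, whose boundary term converges. The integral of its Gaussian curvature is bounded below, and the Gauss equation bounds $\int_{C_k}|\II|^2\,dA$. Summing over the components completes the proof of Theorem~\ref{thm:compact}.

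\begin{thebibliography}{99}
\bibitem{Allard} W.~K. Allard, \emph{On the first variation of a varifold}, Ann. of Math. \textbf{95} (1972), 417--491.
\bibitem{AA} W.~K. Allard and F.~J. Almgren, \emph{The structure of stationary one dimensional varifolds with positive density}, Invent. Math. \textbf{34} (1976), 83--97.
\bibitem{BMW} S. Becker-Kahn, P. Minter and N. Wickramasekera, \emph{On the nature of stationary integral varifolds near multiplicity 2 planes}, arXiv:2507.13148.
\bibitem{Chang} S.~X. Chang, \emph{Two-dimensional area minimizing integral currents are classical minimal surfaces}, J. Amer. Math. Soc. \textbf{1} (1988), 699--778.
\bibitem{DSS} C. De Lellis, E. Spadaro and L. Spolaor, \emph{Regularity theory for 2-dimensional almost minimal currents III: Blowup}, J. Differential Geom. \textbf{116} (2020), 125--185.
\bibitem{DW} A. Doan and T. Walpuski, \emph{Castelnuovo's bound and rigidity in almost complex geometry}, Adv. Math. \textbf{379} (2021), 107550.
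\bibitem{EFM} N. Edelen, L.~A. Franco Reyna and P. Minter, \emph{Entire area-minimizing surfaces in $\R^4$ are algebraic}, arXiv:2602.02997.
\bibitem{ES} J. Eells and S. Salamon, \emph{Twistorial construction of harmonic maps of surfaces into four-manifolds}, Ann. Scuola Norm. Sup. Pisa \textbf{12} (1985), 589--640.
\bibitem{HS} D. Hoffman and J. Spruck, \emph{Sobolev and isoperimetric inequalities for Riemannian submanifolds}, Comm. Pure Appl. Math. \textbf{27} (1974), 715--727.
\bibitem{LW} C. Li and Y. Wang, \emph{Holomorphicity and sharp systolic estimates for stable minimal surfaces}, arXiv:2611.41897.
\bibitem{LWZ} Y. Li, Y. Wu and J. Zhou, \emph{Complete stable minimal surfaces in $\R^4$ are holomorphic}, arXiv:2612.21105.
\bibitem{Micallef} M.~J. Micallef, \emph{Stable minimal surfaces in Euclidean space}, J. Differential Geom. \textbf{19} (1984), 57--84.
\bibitem{MW} M.~J. Micallef and B. White, \emph{The structure of branch points in minimal surfaces and in pseudoholomorphic curves}, Ann. of Math. \textbf{141} (1995), 35--85.
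\bibitem{OAI} OpenAI, \emph{A codimension-one bound for the singular set of a stationary integral varifold}, preprint, 2026, github.com/openai/math.
\bibitem{Schoen} R. Schoen, \emph{Estimates for stable minimal surfaces in three dimensional manifolds}, Seminar on Minimal Submanifolds, Ann. of Math. Stud. \textbf{103} (1983), 111--126.
\bibitem{SS} R. Schoen and L. Simon, \emph{Regularity of stable minimal hypersurfaces}, Comm. Pure Appl. Math. \textbf{34} (1981), 741--797.
\bibitem{Stoll} W. Stoll, \emph{The growth of the area of a transcendental analytic set, I and II}, Math. Ann. \textbf{156} (1964), 47--78 and 144--170.
\bibitem{Wick} N. Wickramasekera, \emph{A regularity and compactness theory for immersed stable minimal hypersurfaces of multiplicity at most 2}, J. Differential Geom. \textbf{80} (2008), 79--173.
\bibitem{Zhang} Z. Zhang, \emph{Area bounds for the genus and total curvature of simple pseudoholomorphic curves}, arXiv:2611.39204.
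\end{thebibliography}
\end{document}
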